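\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{localtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathbb M}
\newcommand{\W}{\mathbb W}
\newcommand{\sN}{\mathsf N}
\newcommand{\af}{\hat{\mathfrak g}}
\newcommand{\ot}{\otimes}
\newcommand{\as}{\operatorname{Hom}_{\mathrm{as}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
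\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\IC}{IC}

\title[Socle filtration of chiral differential operators]{On the socle filtration of the vertex algebra of chiral differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper determines the bimodule structure of the chiral differential operators on a simple group at every noncritical rational level, sharpening the filtration theorem of M.~Zhu [Z2].

Let $G$ be a simply connected simple complex group with Lie algebra $\mf g$, roots $\Phi$, dominant weights $P^+$ and dual Coxeter number $h^\vee$. Let $\V$ be the vertex algebra of chiral differential operators on $G$ in level $k$ ([AG], [GMS]). The affine Lie algebra $\af$ acts on $\V$ in two commuting ways, in the levels $k$ and $\bar k=-2h^\vee-k$. By a submodule of $\V$ we mean a submodule for $\af_k\oplus\af_{\bar k}$. For $\lambda\in P^+$ we write $V_{\lambda,k}$ for the Weyl module, $L_{\lambda,k}$ for its simple quotient and $V^c_{\lambda,k}$ for its contragredient. We put $\lambda^*=-w_0\lambda$, where $w_0$ is the longest element of the Weyl group $W_0$.

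For irrational $k$, the bimodule $\V$ is the direct sum of the simple modules $V_{\lambda,k}\ot V_{\lambda^*,\bar k}$ ([FS], [Z1]). Its structure at the critical level was found by Frenkel and Gaitsgory [FG]. Inversion on $G$ exchanges $k$ and $\bar k$, so the remaining case is
$$\varkappa=k+h^\vee\in\Q_{>0},$$
which we assume from now on. Here Zhu constructed an increasing filtration of $\V$ with factors $V_{\lambda,k}\ot V^c_{\lambda,\bar k}$ and a decreasing one with factors $V^c_{\lambda,k}\ot V_{\lambda,\bar k}$, $\lambda\in P^+$. These filtrations are infinite, their factors are reducible in general, and they do not show how the factors are glued together. We shall see that $\V$ has a canonical finite filtration with semisimple layers, and that this filtration is determined by a single operator.

Normalize the invariant form so that long roots have square length $2$. For $\alpha\in\Phi$, let $p_\alpha$ be the numerator of $2\varkappa/(\alpha,\alpha)$ in lowest terms, and put $p_i=p_{\alpha_i}$ for the simple roots. Let $W$ be the affine Weyl group generated by the reflections in the hyperplanes $\langle\eta,\alpha^\vee\rangle\in p_\alpha\Z$. Two weights $\lambda,\mu\in P^+$ are \emph{linked} if $\mu+\rho\in W(\lambda+\rho)$. To a linkage class $b$ we attach the number
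$$a=a_b=\#\{\alpha\in\Phi^+ : p_\alpha\nmid\langle\lambda+\rho,\alpha^\vee\rangle\},\qquad\lambda\in b.$$
Write $\lambda=\lambda^0+\lambda^1$ with $0\le\langle\lambda^0,\alpha_i^\vee\rangle<p_i$ and $\langle\lambda^1,\alpha_i^\vee\rangle\in p_i\Z$. With $\varpi_i$ the fundamental weights, set
$$\sigma=\sum_i(p_i-1)\varpi_i,\qquad \hat\lambda=2\sigma+w_0\lambda^0+\lambda^1 .$$
The map $\lambda\mapsto\hat\lambda$ is a bijection from $b$ onto $\hat b=b\cap(\sigma+P^+)$. Let $x_\lambda\in W$ carry the fundamental alcove to the alcove containing $\lambda+\rho+\epsilon\rho$ for small $\epsilon>0$. Let $n_{\nu,\lambda}=n_{x_\nu,x_\lambda}\in\Z[v]$ be the antispherical Kazhdan--Lusztig polynomial, normalized as in [S1]. Finally, let $\sN$ be the nilpotent part of the Sugawara operator $L_0$ of $\af_k$.

\begin{localtheorem}\label{main}
Let $k\in\Q$, $k>-h^\vee$. There is a decomposition $\V=\bigoplus_b\V_b$ over the linkage classes with the following properties, where $a=a_b$.
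\begin{enumerate}
\item If $a>0$, then $\V_b$ is indecomposable. If $a=0$, then $\V_b$ is the direct sum of the modules $V_{\lambda,k}\ot V_{\lambda^*,\bar k}$, $\lambda\in b$, and these are simple.

\item The socle and radical filtrations of $\V_b$ coincide and have exactly $2a+1$ layers. Write this filtration as
$$0=\W_{-a-1}\subset\W_{-a}\subset\dots\subset\W_a=\V_b .$$
It is the monodromy filtration of $\sN$: we have $\sN\W_j\subset\W_{j-2}$, and
$\sN^j:\gr_j\V_b\to\gr_{-j}\V_b$ is an isomorphism for every $j\ge0$.

\item The layers are direct sums of modules $L_{\lambda,k}\ot L_{\mu^*,\bar k}$ with $\lambda,\mu\in b$, and
$$\sum_j\,[\gr_j\V_b:L_{\lambda,k}\ot L_{\mu^*,\bar k}]\,v^{a-j}=\sum_{\nu\in b}n_{\nu,\lambda}\,n_{\nu,\hat\mu}.$$
The socle and the head of $\V$ are both isomorphic to
$$\bigoplus_{\lambda\in P^+}L_{\hat\lambda,k}\ot L_{\lambda^*,\bar k}.$$

\item The socle filtration of $\V$ induces, term by term, the socle filtration of each factor of Zhu's increasing filtration. Hence $\V$ and $\bigoplus_\lambda V_{\lambda,k}\ot V^c_{\lambda,\bar k}$ have isomorphic socle layers. Likewise the radical filtration of $\V$ induces that of each factor of the decreasing filtration.
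\end{enumerate}
\end{localtheorem}

There is no restriction on the type of $\mf g$, on the numerator of $\varkappa$, or on the regularity of the weights. It follows that the largest Jordan block of $L_0$ on $\V$ has size at most $|\Phi^+|+1$, with equality exactly at the admissible levels. The proof also identifies $\V_b$ up to isomorphism (Theorem \ref{model}).

The proof has three ingredients. The first is the duality of Arkhipov [A] and Soergel [S2] between the levels $k$ and $\bar k$, which also underlies [Z2]. We use $\V$ itself as its kernel.

The second is Fiebig's description of the category $\mc O$ in positive level ([F1], [F2]), together with Koszulity ([BGS], [SVV]). In this description $\sN$ becomes the Chern class of an ample line bundle on a partial affine flag variety.

The third is the relative hard Lefschetz theorem [BBD] for convolution. Its meaning for Soergel bimodules was explained by Elias and Williamson [EW2]. The main step of this paper is to identify the multiplicity spaces of $\V$ with the multiplicity spaces of one fixed simple perverse sheaf in convolution products. This rests on the alcove combinatorics of Lusztig [L] and Soergel [S1].

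Related results are known for a single copy of $\af$ and for quantum groups. McRae and Yang [MY] described the projective modules of affine $\mf{sl}_2$ at admissible levels. Andersen and Kaneda [AK] studied the rigidity of projective and tilting modules for quantum groups, and Hazi [H] constructed symmetric semisimple filtrations of tilting modules. For projective-injective modules in finite type see [MS]. The model for comparing a monodromy filtration with a socle filtration is the proof of the Jantzen conjectures in [BB]. We know of no earlier determination of the socle filtration of $\V$, or of the Jordan blocks of $L_0$ on it, at general rational levels.

Section 2 sets up the duality. Section 3 recalls the description of the projective modules in level $k$ and computes $\sN$ on them. Section 4 proves the Lefschetz property. Section 5 treats the dual level, and Section 6 deduces Theorem \ref{main}.

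\section{The bimodule $\V$ and equivalence of categories}

For $l\in\{k,\bar k\}$, let $\mc C_l$ be the category of $\af$-modules of level $l$ on which the action of $\mf g[t]$ integrates to a rational action of $G[[t]]$. Let $\mc F_l\subset\mc C_l$ consist of the modules with a finite Weyl filtration. Put $\af_{<0}=\mf g\ot t^{-1}\C[t^{-1}]$ and $h(\lambda)=(\lambda,\lambda+2\rho)/2\varkappa$. We use the following standard facts ([KL], [S2]).

The Sugawara operator is locally finite on objects of $\mc C_l$. Its nilpotent part commutes with $\af$ and with all homomorphisms. Its lowest eigenvalue is $h(\lambda)$ on $V_{\lambda,k}$ and $-h(\lambda)$ on $V_{\lambda,\bar k}$. Consequently:
\begin{itemize}
\item the endomorphisms of a Weyl module are scalars;
\item the simple subquotients $L_{\mu,k}$ of $\rad V_{\lambda,k}$ have $h(\mu)>h(\lambda)$;
\item $\rad V_{\lambda,\bar k}$ has finite length, and its factors $L_{\mu,\bar k}$ have $h(\mu)<h(\lambda)$;
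\item $\Ext^1_{\mc C_k}(V_{\mu,k},V_{\nu,k})=0$ if $h(\mu)\le h(\nu)$.
\end{itemize}
Every finitely generated object of $\mc C_l$ is a quotient of an object of $\mc F_l$. The objects of $\mc F_l$ are those objects of $\mc C_l$ which are graded free of finite rank over $U(\af_{<0})$, so $\mc F_l$ is closed under kernels of surjections. We never assume that a module of level $k$ has finite length.

The vertex algebra $\V$ contains $\B=\mc O(G[[t]])$, on which the two copies of $\mf g[t]$ act by the two regular representations. For either action of $\af$, the module $\V$ is induced from $\B$ ([AG]; see also [Z1, \S3]). Define
$$F(M)=\Hom_{\af_k}(M,\V),\qquad \bar F(M')=\Hom_{\af_{\bar k}}(M',\V).$$
These are modules of levels $\bar k$ and $k$ through the remaining action on $\V$.

\begin{prop}\label{duality}
The functors $F$ and $\bar F$ are mutually inverse exact contravariant equivalences between $\mc F_k$ and $\mc F_{\bar k}$, and $F(V_{\lambda,k})\cong V_{\lambda^*,\bar k}$. For $M,M'\in\mc F_k$ there is a natural isomorphism
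\begin{equation}\label{kernel}
\Hom_{\af_k\oplus\af_{\bar k}}(M\ot F(M'),\V)\cong\Hom_{\af_k}(M,M').
\end{equation}
\end{prop}

\begin{proof}
Using the second action, write $\V\cong U(\af_{<0})\ot\B$. The first copy of $G[[t]]$ acts only on the factor $\B$, so $\V$ is an injective rational module for it. Let $V_\lambda$ be the simple $G$-module of highest weight $\lambda$. Frobenius reciprocity gives $\Ext^1_{\mc C_k}(V_{\lambda,k},\V)=0$ and
$$F(V_{\lambda,k})\cong U(\af_{<0})\ot\Hom_{G[[t]]}(V_\lambda,\B)\cong V_{\lambda^*,\bar k}.$$
Thus $F$ is exact on $\mc F_k$ and takes values in $\mc F_{\bar k}$. The same argument applies to $\bar F$.

If $M$ is a Weyl module, the evaluation map $M\to\bar FF(M)\cong M$ is nonzero, hence invertible. By exactness it is invertible for all $M\in\mc F_k$, and similarly in level $\bar k$. Finally, the left side of \eqref{kernel} is $\Hom_{\af_k}(M,\bar FF(M'))$.
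\end{proof}

\section{Realization of projective modules by Soergel bimodules}

Fix a linkage class $b$ and put $a=a_b$. Extend each object of $\mc C_k$ to the Kac--Moody algebra $\af\oplus\C d$ by letting $-d$ act as the semisimple part of $L_0$. Its Casimir operator is then
\begin{equation}\label{casimir}
\Omega=2\varkappa(L_0+d)=2\varkappa\sN .
\end{equation}
Let $\tilde{\mf h}$ be the Cartan subalgebra and $\tilde\rho=\rho+h^\vee\Lambda_0$. The highest weight of $V_{\lambda,k}$ is $\tilde\lambda=\lambda+k\Lambda_0-h(\lambda)\delta$, and $\tilde\lambda+\tilde\rho$ has the same norm as $\tilde\rho$.

The integral real roots are the $\alpha+n\delta$ with $2n\varkappa/(\alpha,\alpha)\in\Z$. The action on weights of level $\varkappa$ modulo $\delta$ identifies the integral Weyl group with $W$. The numbers $p_\alpha$ are either constant or proportional to $1/(\alpha,\alpha)$. Hence $\Phi'=\{p_\alpha\alpha\}$ is an irreducible root system and $W=W_0\ltimes\Z\Phi'$. The weight lattice of $\Phi'$ is $X'=\bigoplus_i\Z p_i\varpi_i$, and its Weyl vector is $\rho'=\sigma+\rho$.

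The weights $\tilde\lambda+\tilde\rho$, $\lambda\in b$, lie in one $W$-orbit. Let $\xi$ be its dominant element. The stabilizer of $\xi$ is a finite parabolic subgroup $W_J$, whose longest element $w_J$ has length
$$\ell(w_J)=|\Phi^+|-a .$$
Let $W^J$ be the set of \emph{longest} representatives of $W/W_J$. Let $\mf a$ be the fundamental alcove, and $W^+$ the set of $x\in W$ with $x\mf a$ dominant; these are the shortest representatives of $W_0\backslash W$. Then $\lambda\mapsto x_\lambda$ is a bijection $b\to W^J\cap W^+$, and $x_\lambda\xi=\tilde\lambda+\tilde\rho$.

The simple integral roots and coroots make $\tilde{\mf h}$ a realization of an affine Cartan matrix. Let $\mc G\supset\mc P\supset\mc B$ be the corresponding Kac--Moody group, its parabolic subgroup of type $J$ and its Borel subgroup. Let $S=\operatorname{Sym}(\tilde{\mf h}^*)$, with $\tilde{\mf h}^*$ in degree $2$, and let $S^J$ be the ring of $W_J$-invariants. Homomorphisms of graded objects are taken in all degrees.

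Let $B_x$, $x\in W$, be the indecomposable Soergel bimodules. Equivariant cohomology is a monoidal equivalence from $\mc B$-equivariant semisimple complexes on $\mc G/\mc B$ to Soergel bimodules, and takes $\IC_x$ to $B_x$ (see [BY, \S3]). In particular the classes of the $B_x$ form the Kazhdan--Lusztig basis, whose coefficients we denote by $h_{z,x}$. For $x\in W^J$, let $B^J_x$ be the indecomposable singular Soergel $(S,S^J)$-bimodule [W], normalized by $B^J_x\ot_{S^J}S\cong B_x$. Set
$$\tilde A=\bigoplus_{x,y\in W^J}e_y\tilde Ae_x,\qquad e_y\tilde Ae_x=\C\ot_S\Hom(B^J_x,B^J_y),$$
where $e_x$ is the identity of $B^J_x$. A module over an algebra of this kind is always assumed to be the direct sum of the images of the idempotents.

Let $\mc O_\xi$ be the block of the category $\mc O$ containing the Verma modules $M(x)$ of highest weights $x\xi-\tilde\rho$. As in [F1], its objects are weight modules that are locally finite over the Borel subalgebra. Let $L(x)$ be the simple quotient of $M(x)$ and $P(x)$ its projective cover. Identify $\tilde{\mf h}$ with $\tilde{\mf h}^*$ by the form, and let $R$ be the localization of $S$ at the ideal $S_+$ of elements of positive degree. The deformed modules $M_R(x)$, $P_R(x)$ have their weights shifted by the tautological $R$-valued weight $\tau$.

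We quote the following two results. The first is due to Fiebig ([F1], [F2]), the link with intersection cohomology being [BM]; see also [SVV, \S4].

\begin{prop}\label{fiebig}
For $x,y\in W^J$ there are isomorphisms, compatible with composition,
$$\Hom(P_R(x),P_R(y))\cong R\ot_S\Hom(B^J_x,B^J_y).$$
They specialize to $\Hom(P(x),P(y))\cong e_y\tilde Ae_x$. Let $f\in S$ and $g\in S^J$. An element of the center of the deformed block that acts on every $M_R(z)$ by $f+z(g)$ corresponds to the map $m\mapsto fm+mg$. Moreover $P(y)$ has a Verma filtration, and $(P(y):M(x))=[M(x):L(y)]=h_{x,y}(1)$.
\end{prop}

\begin{prop}[{[BGS, \S\S1.4, 4.4], [SVV]}]\label{koszul}
The graded algebra $\tilde A$ is the Ext algebra of the intersection complexes of the Schubert varieties in $\mc G/\mc P$. It is nonnegatively graded, $\tilde A_0$ is spanned by the $e_x$, and Verdier duality gives a graded anti-automorphism fixing the $e_x$. For $x\in W^J$ and $\varepsilon=\sum_{y\le x}e_y$, the algebra $\varepsilon\tilde A\varepsilon$ is Koszul. In particular $\tilde A$ is generated in degrees $0$ and $1$.
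\end{prop}

The category $\mc C_k$ is the product of subcategories $\mc C_{k,b}$. Here $\mc C_{k,b}$ consists of the objects of $\mc O_\xi$ whose simple subquotients are among the $L(x_\lambda)=L_{\lambda,k}$. The projective cover $P_\lambda$ of $L_{\lambda,k}$ in $\mc C_k$ is the largest quotient of $P(x_\lambda)$ in this subcategory. Let $A$ be the quotient of $\tilde A$ by the ideal generated by the $e_x$ with $x\notin W^+$, and write $e_\lambda=e_{x_\lambda}$. Then
$$e_\mu Ae_\lambda=\Hom(P_\lambda,P_\mu),$$
and $M\mapsto\bigoplus_\lambda\Hom(P_\lambda,M)$ identifies $\mc C_{k,b}$ with the category of right $A$-modules. The algebra $A$ is generated in degrees $0$ and $1$, and inherits the anti-automorphism of $\tilde A$.

\begin{lemma}\label{sugawara}
The operator $\varkappa\sN$ acts on $P_\lambda$ as the element of $e_\lambda A_2e_\lambda$ given by right multiplication by $\xi\in S^J$ on $B^J_{x_\lambda}$.
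\end{lemma}

\begin{proof}
The Casimir operator acts on $M_R(z)$ by
$$(z\xi+\tau,z\xi+\tau)-(\tilde\rho,\tilde\rho)=(\tau,\tau)+2z(\xi)\in S.$$
Left multiplication by $(\tau,\tau)\in S_+$ is zero in $\tilde A$. Now apply Proposition \ref{fiebig} and \eqref{casimir}.
\end{proof}

The antispherical module of the Hecke algebra has a standard basis $N_z$ and a Kazhdan--Lusztig basis $\underline N_y=\sum_z n_{z,y}N_z$, both indexed by $W^+$. One has $n_{z,y}=\sum_{w\in W_0}(-v)^{\ell(w)}h_{wz,y}$ ([S1, \S3]). The module $P_\lambda$ lies in $\mc F_k$, and BGG reciprocity and Weyl's character formula give
\begin{equation}\label{bgg}
(P_\lambda:V_{\nu,k})=[V_{\nu,k}:L_{\lambda,k}]=n_{\nu,\lambda}(1).
\end{equation}
Since $x_\lambda s<x_\lambda$ for $s\in J$, the polynomial $n_{z,x_\lambda}$ vanishes unless $z\in x_\nu W_J$ for some $\nu\in b$, and
\begin{equation}\label{coset}
n_{x_\nu w,x_\lambda}=v^{\ell(w)}n_{\nu,\lambda}\qquad(w\in W_J).
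\end{equation}

Let $\Pi$ be the box $0<\langle\eta,\alpha_i^\vee\rangle<p_i$. For $x\in W^+$ there is a unique $u\in X'$ with $x\mf a\subset u-\Pi$. Define $\hat x$ by $\hat x\mf a=u+w_0(x\mf a-u)$. This is a bijection from $W^+$ onto the set $\mathbf c$ of all $y$ for which $y\mf a-\rho'$ is dominant.

\begin{prop}[{[S1, Theorems 5.1 and 5.3]}]\label{alcove}
For $x\in W^+$ we have $n_{x,\hat x}=v^{|\Phi^+|}$, and $n_{z,\hat x}=0$ unless $z\ge x$. The elements $\underline N_y$, $y\in\mathbf c$, span a submodule of the antispherical module.
\end{prop}

\begin{lemma}\label{embed}
Let $\mu\in b$. Then $x_{\hat\mu}\in\mathbf c$ and $\sum_\nu n_{\nu,\mu}n_{\nu,\hat\mu}=v^a$. There is an embedding $V_{\mu,k}\hookrightarrow P_{\hat\mu}$ with cokernel in $\mc F_k$.
\end{lemma}

\begin{proof}
Put $x=x_\mu w_J$ and $u=\mu^1+\rho'$. The alcove $x\mf a$ contains $\mu+\rho-\epsilon\rho$, so it lies in $u-\Pi$. Since
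$$u+w_0(\mu+\rho-\epsilon\rho-u)=\hat\mu+\rho+\epsilon\rho,$$
we have $\hat x=x_{\hat\mu}$. By Proposition \ref{alcove} and \eqref{coset}, $n_{\mu,\hat\mu}=v^a$, and $n_{\nu,\hat\mu}\ne0$ implies $x_\nu\ge x_\mu w_J$. If also $n_{\nu,\mu}\ne0$, then $x_\nu\le x_\mu$, so $\nu=\mu$. This proves the formula.

If $x_\nu\ge x_\mu w_J$, then $x_\mu\xi-x_\nu\xi$ is a sum of positive roots, so $h(\nu)\ge h(\mu)$. By \eqref{bgg}, $V_{\mu,k}$ is therefore a Weyl factor of $P_{\hat\mu}$ on which $h$ is minimal. The vanishing of $\Ext^1$ in Section 2 allows us to move it to the bottom of the filtration.
\end{proof}

\section{Hard Lefschetz theorem for the Sugawara operator}

A finite-dimensional graded $\C[\xi]$-module $H$, with $\xi$ of degree $2$, is called \emph{Lefschetz with center $m$} if $\xi^j:H_{m-j}\to H_{m+j}$ is bijective for all $j\ge0$. Let $C=S/S^J_+S\cong H^\bullet(\mc P/\mc B)$, regarded as a graded vector space on which $\xi$ acts by zero. Its graded dimension is $\dim_vC=\sum_{w\in W_J}v^{2\ell(w)}$.

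For Soergel bimodules $B,B'$, let $\as(B,B')$ be the quotient of $\C\ot_S\Hom(B,B')$ by the span of the maps that factor through some $B_z$ with $z\notin W^+$. These are the morphisms of the antispherical category. By the theorem of Libedinsky and Williamson [LW],
\begin{equation}\label{lw}
\dim_v\as(B_x,B_y)=\sum_{z\in W^+}n_{z,x}n_{z,y}\qquad(x,y\in W^+).
\end{equation}
Define $\as$ for singular bimodules in the same way, using the $B^J_z$ with $z\notin W^+$. Thus $e_\mu Ae_\lambda=\as(B^J_{x_\lambda},B^J_{x_\mu})$.

We write $BB'$ for $B\ot_SB'$. An element lies outside $W^+$ exactly when it has a left descent in $W_0$. Hence for $z\notin W^+$ all summands of $B_zB$ are again indexed by elements outside $W^+$, and tensoring on the right descends to $\as$. Soergel bimodules have functorial two-sided duals $B^\vee$, with $B_x^\vee\cong B_{x^{-1}}$ (see [EW1]). The units and counits descend too, so there are natural isomorphisms
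\begin{equation}\label{adj}
\begin{aligned}
\as(B,B')&\cong\as(S,B'B^\vee),\\
\as(B',B)&\cong\as(B'B^\vee,S).
\end{aligned}
\end{equation}

The functor $\ind=-\ot_{S^J}S$ is left adjoint to the restriction $\res$ from $S$ to $S^J$. It is also right adjoint up to a shift, because $S^J\subset S$ is a Frobenius extension. Both functors descend to $\as$, since $\ind B^J_z=B_z$ and $\ind\res B_z$ is a shift of $B_zB_{w_J}$. As $S$ is free over $S^J$, we have $\res B_y\cong B^J_y\ot C$ for $y\in W^J$. Therefore
\begin{equation}\label{sing}
\as(B_{x_\lambda},B_{x_\mu})\cong e_\mu Ae_\lambda\ot C
\end{equation}
as graded $\C[\xi]$-modules, where $\xi$ acts by right multiplication on the bimodules. Comparing with \eqref{lw} and \eqref{coset}, we obtain
\begin{equation}\label{cartan}
\dim_ve_\mu Ae_\lambda=\sum_{\nu\in b}n_{\nu,\lambda}n_{\nu,\mu}.
\end{equation}

Every Soergel bimodule decomposes as $B\cong\bigoplus_zH_z(B)\ot B_z$. The graded multiplicity space $H_z(B)$ is functorial in $B$: it is the quotient of $\Hom(B_z,B)$ by the span of the homogeneous maps that are not split injective.

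\begin{lemma}\label{rhl}
Let $x,y\in W^J$ and $z\in W$. Let $\xi$ act on $B_yB_{x^{-1}}$ by $m\ot m'\mapsto m\xi\ot m'$. Then $H_z(B_yB_{x^{-1}})\cong H\ot C$ as graded $\C[\xi]$-modules, where $H$ is Lefschetz with center $-\ell(w_J)$.
\end{lemma}

\begin{proof}
The closure $\mc G_y$ of $\mc By\mc B$ is stable under $\mc P$ on the right. The Schubert variety $X_{x^{-1}}\subset\mc G/\mc B$ is stable under $\mc P$ on the left. So the convolution morphism factors as
$$Y=\mc G_y\times^{\mc B}X_{x^{-1}}\xrightarrow{\ f\ }Z=\mc G_y\times^{\mc P}X_{x^{-1}}\xrightarrow{\ m\ }\mc G/\mc B .$$
Here $Y$ and $Z$ are projective varieties, and $f$ is a bundle with fiber $\mc P/\mc B$. The degree $i$ part of $H_z(B_yB_{x^{-1}})$ is the multiplicity space of $\IC_z$ in ${}^pH^i(m_*f_*\IC_Y)$.

The weight $\xi$ vanishes on the simple coroots in $J$ and takes positive integer values on the others. Adding a multiple of $\delta$ does not change its action on $H_z$, because the $W$-invariant element $\delta$ acts as left multiplication. We may thus assume that $\xi$ defines an ample line bundle $\mc L$ on $\mc G/\mc P$. Let $\pi:Z\to\mc G/\mc P$ be the first projection. Up to sign, the action of $\xi$ is induced by the Chern class of $f^*\pi^*\mc L$.

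The Leray--Hirsch theorem and the projection formula give
$$f_*\IC_Y\cong\IC_Z[\ell(w_J)]\ot C,$$
compatibly with this Chern class. The map $(\pi,m):Z\to\mc G/\mc P\times\mc G/\mc B$ is a closed embedding, so $\pi^*\mc L$ is relatively ample for $m$. By the relative hard Lefschetz theorem [BBD, 6.2.10], the $j$-th power of its Chern class is an isomorphism
$${}^pH^{-j}(m_*\IC_Z)\longrightarrow{}^pH^{j}(m_*\IC_Z).$$
Take for $H$ the graded multiplicity space of $\IC_z$ in $m_*\IC_Z[\ell(w_J)]$.
\end{proof}

Let $\mc S_{\mathbf c}$ be the category of finite sums of shifts of the $B_z$ with $z\in\mathbf c$ or $z\notin W^+$. By Proposition \ref{alcove}, it is stable under tensoring on the right with any Soergel bimodule. Put $z_0=\hat1\in\mathbf c$.

\begin{lemma}\label{functor}
For $B\in\mc S_{\mathbf c}$ there are natural isomorphisms
$$H_{z_0}(B)\cong\as(S,B),\qquad H_{z_0}(B)\cong\as(B,S)^*.$$
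The first one raises degrees by $|\Phi^+|$.
\end{lemma}

\begin{proof}
By \eqref{lw}, both $\as(S,B_{\hat x})$ and $\as(B_{\hat x},S)$ have graded dimension $n_{1,\hat x}$. By Proposition \ref{alcove} this is $v^{|\Phi^+|}$ for $x=1$ and zero otherwise. So each of the three functors sends $B_{z_0}$ to a line and all other $B_z$ in $\mc S_{\mathbf c}$ to zero. Each kills the endomorphisms of $B_{z_0}$ of positive degree, and the remaining homogeneous endomorphisms are scalars. Choosing bases of the three lines identifies the functors on indecomposable objects, hence on $\mc S_{\mathbf c}$.
\end{proof}

\begin{theorem}\label{lefschetz}
Let $\lambda,\mu\in b$.
\begin{enumerate}
\item The space $e_{\hat\mu}Ae_\lambda$ is Lefschetz with center $a$.
\item The module $P_{\hat\mu}=e_{\hat\mu}A$ is the injective hull of $L_{\hat\mu,k}$ in $\mc C_k$. It lives in degrees $0,\dots,2a$, and its socle is its component of degree $2a$.
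\end{enumerate}
\end{theorem}

\begin{proof}
Put $x=x_\lambda$ and $y=x_{\hat\mu}\in\mathbf c$. By \eqref{sing}, \eqref{adj} and Lemma \ref{functor}, the $\C[\xi]$-module $e_{\hat\mu}Ae_\lambda\ot C$ is $H_{z_0}(B_yB_{x^{-1}})$ with degrees raised by $|\Phi^+|$. Lemma \ref{rhl} now gives
$$e_{\hat\mu}Ae_\lambda\ot C\cong H\ot C,$$
where $H$ is Lefschetz with center $|\Phi^+|-\ell(w_J)=a$. A finite-dimensional graded $\C[\xi]$-module is determined by its class in the split Grothendieck group, which is free over $\Z[v^{\pm1}]$ on the Jordan blocks. We may therefore cancel $C$. This proves (1).

For any Soergel bimodule $B$ we have $B_yB^\vee\in\mc S_{\mathbf c}$. Ignoring gradings, we get
\begin{align*}
\as(B,B_y)&\cong\as(S,B_yB^\vee)\\
&\cong\as(B_yB^\vee,S)^*\cong\as(B_y,B)^*,
\end{align*}
naturally in $B$. Take $B=\ind B'$ and use both adjunctions. This gives $\as(B',\res B_y)\cong\as(\res B_y,B')^*$, naturally in $B'$. Hence the sum of $|W_J|$ copies of $e_{\hat\mu}A$ is isomorphic to the sum of $|W_J|$ copies of $\bigoplus_\nu(e_\nu Ae_{\hat\mu})^*$. The latter module is the injective hull of $L_{\hat\mu,k}$. Both modules have local endomorphism rings, so they are isomorphic.

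By (1), $e_{\hat\mu}A$ vanishes above degree $2a$, and its component of degree $2a$ is a line. This line is a submodule, hence it is the socle.
\end{proof}

We write $\soc^j$ and $\rad^j$ for the terms of the socle and radical filtrations. A module is \emph{rigid} if the two filtrations are finite and coincide. The next lemma is a form of [BGS, Proposition 2.4.1] that does not require finite length.

\begin{lemma}\label{grading}
Let $D$ be a nonnegatively graded algebra, generated in degrees $0$ and $1$, with $D_0$ spanned by orthogonal idempotents. Let $M$ be a graded $D$-module living in degrees $m,\dots,n$. If $M_m$ generates $M$, then $\rad^jM=M_{\ge m+j}$. If $\soc M=M_n$, then $\soc^jM=M_{>n-j}$.
\end{lemma}

\begin{proof}
The ideal $D_{>0}$ acts nilpotently on $M$, so a subquotient is semisimple exactly when $D_{>0}$ kills it. Thus $\rad^jM=D_{\ge j}M$, and $\soc^jM$ is the annihilator of $D_j=(D_1)^j$. The first claim follows. If $\soc M=M_n$, then no nonzero homogeneous vector of degree less than $n$ is killed by $D_1$. Repeating this observation proves the second claim.
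\end{proof}

\begin{corollary}\label{weyl}
For $\mu\in b$, the Weyl module $V_{\mu,k}$ is rigid of Loewy length $a+1$, and its socle is $L_{\hat\mu,k}$.
\end{corollary}

\begin{proof}
By Lemma \ref{embed} and \eqref{cartan}, $e_{\hat\mu}Ae_\mu$ is a line of degree $a$, and $V_{\mu,k}$ is the submodule of $e_{\hat\mu}A$ generated by it. This submodule contains the socle, which has degree $2a$. Apply Lemma \ref{grading}.
\end{proof}

For $\mu=0$ this says that the universal affine vertex algebra has a unique minimal nonzero ideal, isomorphic to $L_{2\sigma,k}$. It is simple exactly when $\sigma=0$, in agreement with [GK]. The generators of its maximal ideal are determined in [JSW].

\section{Projective modules in the dual level}

\begin{prop}\label{projective}
For $\mu\in P^+$, the module $Q_\mu=F(P_{\hat\mu})$ is the projective cover of $L_{\mu^*,\bar k}$ in $\mc C_{\bar k}$.
\end{prop}

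\begin{proof}
To see that $Q_\mu$ is projective, we split an arbitrary surjection $M\to Q_\mu$. Since $Q_\mu$ is finitely generated, we may assume $M\in\mc F_{\bar k}$. The kernel $K$ then lies in $\mc F_{\bar k}$, and we obtain an exact sequence
$$0\to P_{\hat\mu}\to\bar F(M)\to\bar F(K)\to0.$$
It splits by Theorem \ref{lefschetz}, so the original surjection splits by Proposition \ref{duality}. The module $Q_\mu$ is indecomposable of finite length, and it maps onto $F(V_{\mu,k})=V_{\mu^*,\bar k}$ by Lemma \ref{embed}.
\end{proof}

Put
$$E=\bigoplus_{\mu,\nu\in b}e_{\hat\mu}Ae_{\hat\nu}.$$
We have $\Hom(Q_\mu,Q_\nu)=\Hom(P_{\hat\nu},P_{\hat\mu})$. Hence $\mc C_{\bar k}$ is a product of subcategories $\mc C_{\bar k,b}$, where $\mc C_{\bar k,b}$ has the simple objects $L_{\mu^*,\bar k}$, $\mu\in b$. The functor $\bigoplus_{\mu\in b}\Hom(Q_\mu,-)$ identifies $\mc C_{\bar k,b}$ with the category of left $E$-modules. In these terms
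$$F(M)=\bigoplus_{\mu\in b}\Hom(M,P_{\hat\mu})\qquad(M\in\mc F_k\cap\mc C_{k,b}).$$
So $F$ takes graded modules to graded modules and preserves the degrees of maps.

We need two properties of $E$. The first is generation in degree one. This is part of the Koszulity theorem of [SVV] once the gradings are matched. We give a direct argument, in the spirit of [MO].

\begin{lemma}\label{linear}
For $\nu\in b$, the $A$-module $V_{\nu,k}$ has a finite graded resolution by finitely generated projective modules $R_i$, with $R_i$ generated in degree $i$.
\end{lemma}

\begin{proof}
Put $x=x_\nu$. The Verma module $M(x)$ is the quotient of $P(x)$ by the images of all maps from the $P(y)$ with $y<x$, so it is a graded $\tilde A$-module. The kernel of $P(y)\to M(y)$ is filtered by modules $M(z)$ with $z<y$. Hence the minimal graded projective resolution of $M(x)$ is finite and consists of finite sums of modules $P(y)$ with $y\le x$.

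Multiply this resolution by $\varepsilon=\sum_{y\le x}e_y$. We get a minimal resolution of the simple module $M(x)\varepsilon$ over the Koszul algebra $\varepsilon\tilde A\varepsilon$. So the $i$-th term is generated in degree $i$.

Now apply $-\ot_{\tilde A}A$ to the resolution of $M(x)$. The result is a complex $R_\bullet$ of the required form with $H_0=V_{\nu,k}$. Let $\dagger$ denote the usual duality of $\mc O$. The injective hulls $P_\mu^\dagger$ in $\mc C_{k,b}$ have finite filtrations with factors $V_{\lambda,k}^\dagger$. Hence the higher homology of $R_\bullet$ vanishes provided that
$$\Ext^i_{\mc O}(M(x),V^\dagger_{\lambda,k})=0\qquad(i>0,\ \lambda\in b).$$
By the BGG resolution, $V^\dagger_{\lambda,k}$ has a coresolution whose $i$-th term is the sum of the $M(wx_\lambda)^\dagger$ with $w\in W_0$ of length $i$. The group $\Ext^j_{\mc O}(M(x),M(z)^\dagger)$ is zero unless $j=0$ and $z\xi=x\xi$. Since $wx_\lambda\xi=x\xi$ forces $w=1$, the claim follows.
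\end{proof}

\begin{prop}\label{degreeone}
The algebra $E$ is generated in degrees $0$ and $1$.
\end{prop}

\begin{proof}
Put $\Delta_\nu=F(V_{\nu,k})$, where $V_{\nu,k}$ is generated in degree $0$. Applying $F$ to Lemma \ref{linear} gives a graded coresolution $\Delta_\nu\to F(R_\bullet)$. The functor $\Hom(-,F(R_i))=\Hom(R_i,\bar F(-))$ is exact on $\mc F_{\bar k}$. The module $\Delta_\lambda$ has a projective resolution whose terms and syzygies lie in $\mc F_{\bar k}$. Therefore $\Ext^j_E(\Delta_\lambda,F(R_i))=0$ for $j>0$, and $\Ext^i_E(\Delta_\lambda,\Delta_\nu)$ is a subquotient of
$$\Hom_E(\Delta_\lambda,F(R_i))=\Hom_A(R_i,V_{\lambda,k}).$$
In particular it lives in degrees $\ge-i$.

The head of $\Delta_\nu$ is $\Hom(V_{\nu,k},P_{\hat\nu})=e_{\hat\nu}Ae_\nu$, which has degree $a$ for every $\nu$. Shift all the $\Delta_\nu$ by this same amount, so that their heads $\C_\nu$ have degree $0$. The bound above is unchanged.

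We claim that $\Ext^i_E(\Delta_\lambda,\C_\nu)$ lives in degrees $\ge-i$ for all $i$. We use induction on $h(\nu)$ and the exact sequence
$$\Ext^i_E(\Delta_\lambda,\Delta_\nu)\to\Ext^i_E(\Delta_\lambda,\C_\nu)\to\Ext^{i+1}_E(\Delta_\lambda,\rad\Delta_\nu).$$
The composition factors of $\rad\Delta_\nu$ are modules $\C_{\nu'}$ with $h(\nu')<h(\nu)$, placed in degrees $\ge1$. So the last term lives in degrees $\ge-(i+1)+1$, and the claim follows.

If $h(\nu)\ge h(\lambda)$, then $\Hom(\rad\Delta_\lambda,\C_\nu)=0$. Hence $\Ext^1_E(\C_\lambda,\C_\nu)$ embeds in $\Ext^1_E(\Delta_\lambda,\C_\nu)$ and lives in degrees $\ge-1$. Its dual $e_{\hat\nu}(E_{>0}/E_{>0}^2)e_{\hat\lambda}$ is thus concentrated in degree $1$. The anti-automorphism gives the same conclusion for $h(\nu)<h(\lambda)$.
\end{proof}

The second property is connectedness. Let $\sim$ be the equivalence relation on $\hat b$ generated by $\lambda\sim\mu$ whenever $e_\mu Ae_\lambda\ne0$.

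\begin{prop}\label{connected}
If $a>0$, then $\hat b$ is a single equivalence class.
\end{prop}

\begin{proof}
Write the elements of $\sigma+P^+$ as $(\gamma,u)=\sigma+\gamma+u$, where $u\in X'$ is dominant and $0\le\langle\gamma,\alpha_i^\vee\rangle<p_i$. Put $\mathsf A_\eta=\sum_{w\in W_0}(-1)^{\ell(w)}\mathrm e^{w\eta}$. Let $\mf a_\gamma\subset\Pi$ be the alcove containing $\gamma+\epsilon\rho$.

We use the periodic formula [S1, Theorem 5.3] at $v=1$. Lusztig's pattern $\underline P_\gamma$ attached to $\mf a_\gamma$ is a finite $W_0$-invariant combination of alcoves with nonnegative coefficients, in which $\mf a_\gamma$ occurs ([L], [S1, \S4]). For $\lambda=(\gamma,u)$, the formula says that $\sum_zn_{z,x_\lambda}(1)\,z\mf a$ is the dominant part of the alternating sum of the translates of $\underline P_\gamma$ by the vectors $w(u+\rho')$, $w\in W_0$. This alternating sum is anti-invariant under $W_0$. Replace each alcove in it by $\mathrm e^\eta$, where $\eta$ is the point of $W(\lambda+\rho)$ in the closure of the alcove, and divide by $|W_J|$. We obtain
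$$\sum_\nu n_{\nu,\lambda}(1)\,\mathsf A_{\nu+\rho}=q_\gamma\,\mathsf A_{u+\rho'}.$$
Here $q_\gamma$ is independent of $u$, is $W_0$-invariant, has nonnegative coefficients, and contains $\mathrm e^\gamma$.

Let $\chi_u=\mathsf A_{u+\rho'}/\mathsf A_{\rho'}$ be the irreducible characters of the simple Lie algebra with root system $\Phi'$. Let $c_{\gamma\gamma'}$ be the part of $q_\gamma\overline{q_{\gamma'}}$ supported on $X'$, where $\overline{\mathrm e^\eta}=\mathrm e^{-\eta}$. By \eqref{cartan}, $|W_0|\dim\Hom(P_{(\gamma,u)},P_{(\gamma',u')})$ is the constant term of $q_\gamma\overline{q_{\gamma'}}\mathsf A_{u+\rho'}\overline{\mathsf A_{u'+\rho'}}$. Thus
\begin{equation}\label{mult}
\dim\Hom(P_{(\gamma,u)},P_{(\gamma',u')})=[\,c_{\gamma\gamma'}\chi_u:\chi_{u'}\,].
\end{equation}
Taking $u=0$ shows that $c_{\gamma\gamma'}$ is the character of a representation.

For $\lambda\in\hat b$ we have $\lambda\sim\hat\lambda$ by Lemma \ref{embed}. As $a>0$, we have $\lambda^0\ne\sigma$, so
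$$\hat\lambda-\lambda=(\sigma-\lambda^0)+(\sigma-\lambda^0)^*$$
is dominant and nonzero. Hence the equivalence classes are infinite. There are only finitely many $\gamma$. By \eqref{mult}, there must be $(\gamma_0,u_0)\in\hat b$ and $\gamma_1$ such that $c_{\gamma_0\gamma_1}$ is not a multiple of the trivial character.

The product $c_{\gamma_0\gamma_1}c_{\gamma_1\gamma_0}=c_{\gamma_0\gamma_1}\overline{c_{\gamma_0\gamma_1}}$ then contains the adjoint character. So every $\chi_u$ with $u\in\Z\Phi'$ occurs in some power of this product. By \eqref{mult}, $(\gamma_0,u_0)\sim(\gamma_0,u')$ for all dominant $u'\in u_0+\Z\Phi'$.

Finally let $(\gamma,u)\in\hat b$. Since it is linked to $(\gamma_0,u_0)$, there is $w\in W_0$ with $w\gamma-\gamma_0\in u_0-u+\Z\Phi'$. This element is a weight of $c_{\gamma\gamma_0}$. Hence $c_{\gamma\gamma_0}\chi_u$ contains some $\chi_{u'}$ with $u'\in u_0+\Z\Phi'$, and $(\gamma,u)\sim(\gamma_0,u')\sim(\gamma_0,u_0)$.
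\end{proof}

\section{Filtrations of the vertex algebra $\V$}

Let $\mc C$ be the category of $\af_k\oplus\af_{\bar k}$-modules that lie in $\mc C_k$ for the first action and in $\mc C_{\bar k}$ for the second. We have
$$\Hom(P_\lambda\ot Q_\mu,X)=\Hom(Q_\mu,\Hom(P_\lambda,X)),$$
so the modules $P_\lambda\ot Q_\mu$, $\lambda,\mu\in P^+$, are finitely generated projective generators of $\mc C$. Those with $\lambda,\mu\in b$ generate a direct factor of $\mc C$. The functor
$$X\longmapsto\bigoplus_{\lambda,\mu\in b}\Hom(P_\lambda\ot Q_\mu,X)$$
identifies this factor with the category of $(E,A)$-bimodules. Let $\V_b$ be the component of $\V$ in it.

\begin{theorem}\label{model}
We have $\V=\bigoplus_b\V_b$. The module $\V_b$ corresponds to the $(E,A)$-bimodule
$$\M=\bigoplus_{\mu\in b}e_{\hat\mu}A,$$
and $\varkappa\sN$ corresponds to multiplication by $\xi$. Evaluation induces an isomorphism
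$$\Big(\bigoplus_{\mu\in b}Q_\mu\Big)\ot_E\Big(\bigoplus_{\mu\in b}P_{\hat\mu}\Big)\cong\V_b .$$
\end{theorem}

\begin{proof}
By \eqref{kernel}, $\Hom(P_\lambda\ot Q_\mu,\V)\cong\Hom(P_\lambda,P_{\hat\mu})$, naturally in both variables. This is zero unless $\lambda$ and $\mu$ are linked, and it is $e_{\hat\mu}Ae_\lambda$ if both lie in $b$. For a map $\phi:P_\lambda\ot Q_\mu\to\V$ we have $\sN\phi=\phi(\sN\ot1)$, so Lemma \ref{sugawara} gives the action of $\sN$. The evaluation map corresponds to the isomorphism $E\ot_E\M\to\M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(2) By Theorem \ref{lefschetz}, $\M$ lives in degrees $0,\dots,2a$. It is generated by $\M_0$. Its socle over $A$ is $\M_{2a}$, hence so is its socle as a bimodule. The algebra $E\ot A^{\mathrm{op}}$ is generated in degrees $0$ and $1$ by Proposition \ref{degreeone}. So Lemma \ref{grading} gives
$$\rad^{a-j}\M=\soc^{a+j+1}\M=\M_{\ge a-j}\qquad(-a\le j\le a).$$
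Let $\W_j$ be the corresponding submodule of $\V_b$. The assertions about $\sN$ follow from Theorems \ref{model} and \ref{lefschetz}(1).

(3) The multiplicity of $L_{\lambda,k}\ot L_{\mu^*,\bar k}$ in $\gr_j\V_b$ is $\dim e_{\hat\mu}A_{a-j}e_\lambda$, which is given by \eqref{cartan}. The head $\M_0$ has the basis $e_{\hat\mu}$, $\mu\in b$, and $\sN^a$ identifies it with the socle.

(1) If $a=0$, then $\hat\lambda=\lambda$ on $b$ and $\M=E=A=A_0$. Both $\mc C_{k,b}$ and $\mc C_{\bar k,b}$ are semisimple, and the assertion follows.

Let $a>0$ and suppose that $\M=\M'\oplus\M''$. For $\lambda\in\hat b$, the right $A$-module $e_\lambda\M=e_\lambda A$ is indecomposable, so it lies in one of the two summands. For $\lambda,\mu\in\hat b$, a nonzero element of $e_\mu Ae_\lambda$ belongs both to $Ee_\lambda$ and to $e_\mu A$. It therefore forces $e_\lambda A$ and $e_\mu A$ into the same summand. By Proposition \ref{connected}, one summand is zero.

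(4) Enumerate $P^+=\{\nu_1,\nu_2,\dots\}$ so that $h(\nu_i)$ is nondecreasing. The increasing filtration of [Z2, \S4] consists of submodules $\Sigma^i$ with union $\V$ and
$$\Sigma^i/\Sigma^{i-1}\cong X_{\nu_i},\qquad X_\nu=V_{\nu,k}\ot V^c_{\nu,\bar k}.$$
Since $L_{\nu_j,k}$ does not occur in $V_{\nu_l,k}$ for $l>j$, the submodule $\Sigma^i$ is the sum of the images of all $\af_k$-maps $P_{\nu_j}\to\V$ with $j\le i$. So $\Sigma^i\cap\V_b$ corresponds to the graded subbimodule $\sum\M e_{\nu_j}A$, the sum being over $j\le i$ with $\nu_j\in b$. In this way each $X_\nu$, $\nu\in b$, inherits a grading from $\M$.

By Corollary \ref{weyl}, the socle of $X_\nu$ is the simple module $L_{\hat\nu,k}\ot L_{\nu^*,\bar k}$. We claim that it has degree $2a$. Indeed, the line $e_{\hat\nu}A_{2a}e_{\hat\nu}$ is a simple subbimodule of $\M$ of this isomorphism type. It embeds in some factor $X_{\nu'}$, and comparing socles gives $\nu'=\nu$.

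Lemma \ref{grading} now shows that $\soc^jX_\nu=(X_\nu)_{>2a-j}$. This is the filtration induced by $\soc^j\M=\M_{>2a-j}$. Since socle layers are semisimple, each socle layer of $\V$ is the direct sum of the corresponding layers of the $X_\nu$.

The decreasing filtration of [Z2, \S4] consists of the $(\Sigma^i)^\perp$, taken with respect to an invariant form on $\V$. The joint generalized eigenspaces of the two Sugawara operators are finite-dimensional, mutually orthogonal and nondegenerate for this form. Hence $\perp$ reverses the lattice of submodules and exchanges $\soc^j\V$ with $\rad^j\V$. This gives the last assertion.
\end{proof}

\begin{corollary}
The largest Jordan block of $L_0$ on $\V_b$ has size $a+1$. With images and kernels taken in $\V_b$, we have $\soc\V_b=\operatorname{im}\sN^a$, $\rad\V_b=\ker\sN^a$, and
$$\W_j=\sum_{\substack{m,n\ge0\\ m-n=j}}\ker\sN^{m+1}\cap\operatorname{im}\sN^n .$$
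The Loewy length of $\V$ is at most $2|\Phi^+|+1$, with equality if and only if $k$ is admissible.
\end{corollary}

\begin{proof}
The first assertions hold for any monodromy filtration with extreme weights $\pm a$. Some class has $a=|\Phi^+|$ exactly when the open alcove $\mf a$ contains an integral weight, that is, when $\rho\in\mf a$. This means that $k\Lambda_0$ is regular dominant, which for rational $k$ is the condition of admissibility.
\end{proof}

\begin{remark}
Let $\mf g=\mf{sl}_2$, and let $b=\{\lambda_0<\lambda_1<\cdots\}$ be a class with $a=1$. Then $\hat\lambda_j=\lambda_{j+1}$. Write $(i,j)$ for $L_{\lambda_i,k}\ot L_{\lambda_j,\bar k}$. The three layers of $\V_b$ are
$$\bigoplus_{j\ge0}(j+1,j),\qquad\bigoplus_{j\ge0}\big((j,j)\oplus(j+2,j)\big),\qquad\bigoplus_{j\ge0}(j+1,j).$$
\end{remark}

\begin{remark}
In the introduction to [Z1], Zhu suggested that at noncritical integral levels $\V$ should have the bimodule structure of the regular representation of a quantum group. Theorem \ref{model} gives a precise statement of this kind on the affine side, at all noncritical rational levels. Pass to the Serre quotient that discards the $L_{\lambda,k}$ with $\lambda\notin\sigma+P^+$. Then $\M$ becomes $\bigoplus_\nu\M e_{\hat\nu}=E$, the regular bimodule of the algebra governing the Kazhdan--Lusztig category $\mc C_{\bar k,b}$.
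\end{remark}

\begin{remark}
The critical level has to be excluded, because for $k=-h^\vee$ the socle of $\V$ is zero. Indeed, let $\{g_i\}$ be an orthonormal basis of $\mf g$. The unnormalized Sugawara operator
$$T=\sum_i\sum_{j\in\Z}:\!g_i(-j)g_i(j-2)\!:$$
then commutes with both actions, preserves every submodule, and raises the degree by $2$. It is injective, since its leading term for the PBW filtration of $U(\af_{<0})\ot\B$ is multiplication by $\sum_ig_i(-1)^2$. A simple submodule would therefore lie in $\bigcap_nT^n\V=0$.
\end{remark}

\end{document}
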